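# Prescribing the Indices of Measure Equivalence Self-Couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The indices of the ergodic measure equivalence couplings of a countable group with itself form a subgroup of the positive reals. In the standard examples this subgroup is either trivial or the whole half-line, and Gaboriau asked whether it can be discrete and nontrivial. We show that it can. Every finitely generated subgroup of the positive rationals occurs for a group with a finite classifying space, and every countable subgroup of the positive reals occurs for a countable group. Our examples are obtained by attaching Kazhdan groups along a family of subgroups, which forces every self-coupling to respect that family.

## I. Introduction

Measure equivalence, introduced by Gromov [1], is the measurable counterpart of commensurability. An isomorphism between finite-index subgroups of two groups comes with a rational number, the ratio of the two indices. A measure equivalence comes with a real number that plays the same role. This paper concerns the numbers that appear when a group is compared with itself.

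### A. Background on Couplings

A *coupling* of countable groups $\Gamma$ and $\Lambda$ is a nonzero $\sigma$-finite standard measure space $(\Sigma,\mu)$ with commuting measure-preserving actions of $\Gamma$ and $\Lambda$, each having a fundamental domain of finite measure. Writing $\mu(\Sigma/\Gamma)$ and $\mu(\Sigma/\Lambda)$ for these measures, its *index* is $\mu(\Sigma/\Gamma)/\mu(\Sigma/\Lambda)$. The coupling is *ergodic* if the action of $\Gamma\times\Lambda$ is ergodic. Following [2], let

$$I_{\rm ME}(\Gamma)=\{\text{indices of ergodic couplings of }\Gamma\text{ with }\Gamma\}.$$

This is a subgroup of $\mathbb R_{>0}$ and a measure equivalence invariant. It contains the fundamental group of the orbit relation of every free ergodic probability-preserving action of $\Gamma$.

Gaboriau [3] proved that, for every coupling and every $k$, the $\ell^2$-Betti numbers satisfy

$$\frac{\beta_k(\Gamma)}{\mu(\Sigma/\Gamma)}=\frac{\beta_k(\Lambda)}{\mu(\Sigma/\Lambda)}.\tag{1}$$

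Thus $I_{\rm ME}(\Gamma)=\{1\}$ whenever some $\beta_k(\Gamma)$ is finite and nonzero. The same conclusion for lattices in simple Lie groups of higher rank follows from Furman's work [4], [5]. At the other extreme, $I_{\rm ME}(\Gamma)=\mathbb R_{>0}$ for infinite amenable groups, by the Ornstein–Weiss theorem [6]. Gaboriau [2] asked whether $I_{\rm ME}(\Gamma)$ can be discrete and different from $\{1\}$. We know of no earlier example with a value strictly between the two extremes.

### B. Prescribing the Index Group

For a single action, the corresponding problem has been solved. Popa [7] realized every countable subgroup of $\mathbb R_{>0}$ as the fundamental group of a $\mathrm{II}_1$ factor and of an equivalence relation. Ioana, Peterson and Popa [8] did so for factors using free products of amplifications, and Popa and Vaes [9] used free actions of $F_\infty$.

These results rest on the choice of an action, whereas an upper bound for $I_{\rm ME}(\Gamma)$ must hold for all actions at once. Indeed, $I_{\rm ME}(F_\infty)=\mathbb R_{>0}$. Familiar groups that are isomorphic to proper finite-index subgroups of themselves are also too flexible. For instance, $\mathbb Z^3\rtimes \mathrm{SL}_3(\mathbb Z)$ can be rescaled by any real number inside $\mathbb R^3\rtimes\mathrm{SL}_3(\mathbb Z)$.

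### C. Our Approach

We begin with a flexible group $B$ and a family of subgroups. We *mark* each subgroup by adjoining a Kazhdan group that commutes with it. Every self-coupling of the enlarged group must then match marked subgroups with marked subgroups, and we choose the family so that this matching determines the index. We obtain the following results.

1. For every finitely generated $A\le\mathbb Q_{>0}$, there is a group $\Gamma$ with a finite classifying space and $I_{\rm ME}(\Gamma)=A$ (Theorem III.4). The case $A=2^{\mathbb Z}$ answers Gaboriau's question with a finitely presented torsion-free group.
2. For every countable $A\le\mathbb R_{>0}$, there is a countable group $\Gamma$ with $I_{\rm ME}(\Gamma)=A$ (Theorem IV.3). In particular, all discrete subgroups of $\mathbb R_{>0}$ occur.

The matching argument uses the fixed point theorem of Adams and Spatzier [10] and follows Kida's method for amalgamated free products [11]. For related results on graph products, see [12]. The first construction uses the rigidity of line patterns in abelian groups, an idea familiar from quasi-isometric rigidity [13]. Measurable index functions for commensurated cyclic subgroups appear in [14]. The second construction adapts the free products of amplifications in [8].

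Section II develops the marking construction. Section III treats rational index groups, and Section IV extends the result to real ones. Section V discusses what remains open. All proofs are in the Supplemental Materials.

## II. Couplings of Marked Groups

All groups and trees are countable, actions on trees have no inversions, and null sets are ignored. We use the following notation.

- $S/H$: a fundamental domain for $H$ in an invariant set $S$. Its measure is the *$H$-covolume* of $S$. If $f$ is an equivariant map from $S$ to a countable $H$-set, then
$$\text{a fundamental domain for }H_y\text{ in }f^{-1}(y)\text{ is one for }H\text{ in }f^{-1}(Hy).\tag{2}$$
- $K'$: in a self-coupling $\Sigma$ of $\Gamma$, the subgroup $K\le\Gamma$ acting through the second action. Unprimed subgroups act through the first.
- $\Omega(H,K)$: the essential union of all $(H,K)$-pieces. An *$(H,K)$-piece* is an $H\times K'$-invariant subset of $\Sigma$ with finite covolume for both $H$ and $K'$. A non-null piece is a coupling of $H$ and $K$.
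- *Height*: finite groups have height $0$. A group has height at most $h+1$ if it acts on a tree with vertex stabilizers of height at most $h$. Passing to a subgroup does not increase height, and $\mathbb Z^d$ has height at most $d$.

### A. Marking Subgroups with Kazhdan Groups

For each $n\ge2$, fix a torsion-free cocompact lattice $Q(n)$ in $\mathrm{Sp}(n,1)$. It has Kazhdan's property (T) [15]. Its only nonzero $\ell^2$-Betti number is $\beta_{2n}$, which is finite [16]. By (1), these groups are pairwise not measure equivalent, and all their self-couplings have index $1$.

Let $B$ be a group and $(B_j)_{j\in J}$ a countable family of subgroups. Give each $j$ a *label* $n_j\ge2$, and let $Q_j$ be a copy of $Q(n_j)$. The associated *marked group* is

$$\Gamma=\big\langle\, B,\ Q_j\ (j\in J)\ \big|\ [B_j,Q_j]=1\ (j\in J)\,\big\rangle.\tag{3}$$

It is the fundamental group of a star of groups with center $B$, edge groups $B_j$ and outer vertex groups $B_j\times Q_j$. Its Bass–Serre tree is bipartite, with vertex classes $\Gamma/B$ and

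$$V=\bigsqcup_{j\in J}\Gamma/(B_j\times Q_j).$$

Let $v_j\in V$ be the identity coset of $B_j\times Q_j$. A vertex $v=gv_j$ has *type* $j$ and label $n_j$. Its stabilizer is $\Gamma_v=B_v\times Q_v$, where $B_v=gB_jg^{-1}$ and $Q_v=gQ_jg^{-1}$.

Every edge at $v$ has stabilizer $B_v$. Hence $Q_v$ acts freely on $V\setminus\{v\}$, and

$$\Gamma_v\cap\Gamma_u=B_v\cap B_u\qquad(u\ne v).\tag{4}$$

Killing all the $Q_j$ gives a retraction $r:\Gamma\to B$. If $v$ has type $j$, then $r$ maps $B_v$ isomorphically onto a conjugate of $B_j$ in $B$.

### B. Matching the Marked Vertices

Part (a) of the next lemma is due to Adams and Spatzier [10].

**Lemma II.1.** *Let a Kazhdan group $Q$ and a group $K$ have commuting measure-preserving actions on $S$, where $K$ has a fundamental domain of finite measure.*

*(a) If $K$ acts on a tree, there is a $Q$-invariant, $K$-equivariant measurable map from $S$ to its vertices.*

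*(b) If $N\trianglelefteq K$ and $K/N$ has finite height, then $S$ is a countable union of $Q\times N$-invariant sets of finite $N$-covolume.*

A proof is included in Supplementary S1. When $B$ has finite height, the lemma forces a coupling to send each $Q_v$ to exactly one vertex of $V$.

**Theorem II.2.** *Suppose that $B$ has finite height, and let $\Sigma$ be a self-coupling of the marked group $\Gamma$. There is a measurable family of bijections $\varphi_x:V\to V$, $x\in\Sigma$, satisfying*

$$\varphi_{(g,h)x}(gv)=h\varphi_x(v).$$

*The sets $\Sigma_{v,w}=\{x:\varphi_x(v)=w\}$ have the following properties.*

*(a) $\Sigma_{v,w}$ is a $(\Gamma_v,\Gamma_w)$-piece. For $u\ne v$ and $y\ne w$, the set $\Sigma_{v,w}\cap\Sigma_{u,y}$ is a $(B_v\cap B_u,\,B_w\cap B_y)$-piece. In particular, $B_v\cap B_u$ is infinite if and only if $B_{\varphi_x(v)}\cap B_{\varphi_x(u)}$ is infinite.*

*(b) $\Sigma_{v,w}\subset\Omega(Q_v,Q_w)$, and $\varphi_x$ preserves labels.*

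*(c) If almost every $\varphi_x$ maps the orbit $\Gamma v$ onto $\Gamma w$, then fundamental domains for $\Gamma_v$ and $\Gamma_w'$ in $\Sigma_{v,w}$ are fundamental domains for $\Gamma$ and $\Gamma'$ in $\Sigma$, respectively.*

Supplementary S2 contains the proof.

## III. Index Groups $A\le\mathbb Q_{>0}$

### A. The Local Index

Let $\Sigma$ be a self-coupling of $\Gamma$, and let $H,K\le\Gamma$. On the $H\times K'$-invariant subsets of $\Omega(H,K)$, the two covolumes are equivalent $\sigma$-finite measures. There is therefore a unique invariant function $\iota(H,K):\Omega(H,K)\to(0,\infty)$ such that

$$\mu(S/H)=\int_{S/K'}\iota(H,K)\,d\mu$$

for all invariant $S\subset\Omega(H,K)$. We call it the *local index*. Uniqueness gives

$$\iota(gHg^{-1},hKh^{-1})\big((g,h)x\big)=\iota(H,K)(x).\tag{5}$$

In particular, $\Omega(H,K)$ and $\iota(H,K)$ are invariant under the normalizers of $H$ and $K'$.

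**Lemma III.1.** *The local index obeys the following rules.*

*(a) Let $H,K$ be abelian, with finite-index subgroups $H_0,K_0$. Then $\Omega(H_0,K_0)=\Omega(H,K)$ and*
$$\iota(H_0,K_0)=\frac{[H:H_0]}{[K:K_0]}\,\iota(H,K).$$

*(b) If $K_0\le K$ and $\Omega(H,K_0)\cap\Omega(H,K)$ is non-null, then $[K:K_0]<\infty$.*

*(c) Let $L\le\Gamma\times\Gamma'$ be torsion-free and commute with $H\times K'$. Let $S\subset\Omega(H,K)$ and $f:S\to[0,\infty)$ be invariant under $L$, $H$ and $K'$. If $L\times H$ has a fundamental domain in $S$, then so does $L\times K'$, and*
$$\int_{S/(L\times H)}f\,d\mu=\int_{S/(L\times K')}f\,\iota(H,K)\,d\mu.$$
*The same holds with $H$ and $K'$ interchanged and $\iota$ inverted.*

*(d) Let $H=H_0\times H_1\times H_2$ and $K=K_0\times K_1\times K_2$ be free abelian. Wherever all four terms are defined,*
$$\iota(H,K)\,\iota(H_0,K_0)=\iota(H_0H_1,K_0K_1)\,\iota(H_0H_2,K_0K_2).$$

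These rules are proved in Supplementary S3. In (d), we allow $H_0=K_0=1$, in which case $\iota(H_0,K_0)=1$ everywhere.

### B. The Marked Group

The free group $F_2$ realizes $A=\{1\}$. Suppose now that $A\ne\{1\}$ is generated by $p_1/q_1,\dots,p_k/q_k$, with $p_i,q_i$ positive integers. Put

$$G=\big\langle a,b,t_1,\dots,t_k\ \big|\ [a,b]=1,\ \ t_ia^{q_i}t_i^{-1}=a^{p_i}\big\rangle,\qquad B=G\times\langle z\rangle,$$

where $z$ has infinite order. Since $G$ is a multiple HNN extension of $\mathbb Z^2$, the group $B$ acts on a tree with vertex stabilizers $\mathbb Z^3$. It therefore has finite height.

Write $D=\langle a,b,z\rangle$ and $P=\langle a,z\rangle$. We mark the following eight subgroups, using eight different labels.

| $j$ | $Z$ | $+$ | $-$ | $P$ | $0$ | $1$ | $D$ | $D^*$ |
|---|---|---|---|---|---|---|---|---|
| $B_j$ | $\langle z\rangle$ | $\langle az\rangle$ | $\langle a^{-1}z\rangle$ | $P$ | $\langle b,z\rangle$ | $\langle ab,z\rangle$ | $D$ | $D$ |

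The resulting group $\Gamma$ has a finite classifying space, because the star is finite and all its vertex and edge groups have one.

### C. Computing the Index

Let $\Sigma$ be a self-coupling of $\Gamma$ of index $c$, normalized by $\mu(\Sigma/\Gamma')=1$. Since the labels are distinct, $\varphi_x$ preserves types.

**Lemma III.2.** *For every $v\in V$, the function*
$$\tau_v(x)=\iota\big(B_v,B_{\varphi_x(v)}\big)(x)$$
*is defined almost everywhere. It satisfies $\tau_{gv}((g,h)x)=\tau_v(x)$ and*

$$\int_{\Sigma/\Gamma'}\tau_v\,d\mu=c.\tag{6}$$

*Moreover, if $B_u\cap B_v$ has finite index in $B_u$, then $B_{\varphi_x(u)}\cap B_{\varphi_x(v)}$ has finite index in $B_{\varphi_x(u)}$.*

Write $\tau_j=\tau_{v_j}$. The positions of the marked subgroups inside $D$ impose pointwise relations on these functions.

**Lemma III.3.** *Almost everywhere,*

$$\tau_0^2=\tau_D\tau_Z,\qquad \tau_+=\tau_-=\tau_Z,\qquad \tau_Z^2/\tau_0\in A.\tag{7}$$

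*The function $\tau_Z$ is invariant under every element of $\Gamma$ that commutes with $z$.*

The two lemmas are proved in Supplementary S4 and S5. For an ergodic coupling they make $\tau_Z$ constant. Comparing the first two moments of $\tau_0$ then gives $\tau_0=\tau_Z=c$, and the last relation in (7) places $c$ in $A$.

**Theorem III.4.** *Every finitely generated subgroup $A\le\mathbb Q_{>0}$ equals $I_{\rm ME}(\Gamma)$ for a group $\Gamma$ with a finite classifying space. Each element of $A$ is realized by an isomorphism between finite-index subgroups of $\Gamma$.*

The proof is completed in Supplementary S6.

## IV. Extension to Countable $A\le\mathbb R_{>0}$

Irrational indices require subgroups with arbitrary real covolumes. Bass and Lubotzky [17, Ch. 4] showed that, for every $\alpha>0$, the automorphism group of the 3-regular tree contains a lattice $T_\alpha$ of covolume $\alpha$. Two lattices are coupled by the ambient group, with index equal to the ratio of their covolumes. Comparison with a free cocompact lattice in (1) gives

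$$\beta_1(T_\alpha)=C\alpha\tag{8}$$

for a constant $0<C<\infty$.

Let $A\le\mathbb R_{>0}$ be countable. Choose a nontrivial countable free group $\mathbb F$ and a surjection $\lambda:\mathbb F\to A$. Let $\mathcal C$ be the barycentric subdivision of a Cayley tree of $\mathbb F$. The action on $\mathcal C$ is free, and the two endpoints of each edge lie in different orbits. Let $J$ be the set of vertices and edges of $\mathcal C$.

Choose positive weights $\alpha_i$ on the vertices with $\alpha_{\gamma i}=\lambda(\gamma)\alpha_i$. Put $G_i=T_{\alpha_i}$ for each vertex $i$ and $G_e=F_\infty$ for each edge $e$. Define

$$B=\mathop{\ast}_{j\in J}G_j,\qquad B_i=G_i,\qquad B_e=G_i*G_e*G_k\quad\text{for }e=\{i,k\}.$$

The group $B$ has height at most $2$. Choose labels so that $n_j=n_l$ exactly when $j$ and $l$ lie in the same $\mathbb F$-orbit, and let $\Gamma$ be the marked group (3).

The intersections of the marked subgroups record the tree $\mathcal C$. Consequently, an ergodic coupling can change the types only by a translation from $\mathbb F$.

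**Lemma IV.1.** *Every ergodic self-coupling of $\Gamma$ has index $\lambda(\gamma)^{-1}$ for some $\gamma\in\mathbb F$.*

Conversely, couplings of the individual lattices can be assembled into a coupling of $\Gamma$. The assembly creates extra free generators, which the factors $G_e$ absorb.

**Lemma IV.2.** *If $\lambda(\gamma)>1$, then $\Gamma$ has an ergodic self-coupling of index $\lambda(\gamma)^{-1}$.*

The proofs are in Supplementary S7 and S8. Interchanging the two actions inverts the index, and $\Gamma$ itself is an ergodic self-coupling of index $1$. The two lemmas therefore give the following theorem.

**Theorem IV.3.** *Every countable subgroup $A\le\mathbb R_{>0}$ equals $I_{\rm ME}(\Gamma)$ for some countable group $\Gamma$.*

## V. Conclusion and Discussion

We have shown that every countable subgroup of $\mathbb R_{>0}$ is an index group, and that nontrivial discrete index groups already occur among finitely presented groups. For each group constructed here, every free ergodic probability-preserving action has an orbit relation whose fundamental group lies in the prescribed group $A$.

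Two questions are not settled by these constructions. The groups of Section IV retract onto infinite free products, so they are not finitely generated. We do not know whether a finitely generated group can have index group $\alpha^{\mathbb Z}$ with $\alpha$ irrational. We also do not determine which uncountable proper subgroups of $\mathbb R_{>0}$ occur.

# Supplemental Materials

## S1. Proof of Lemma II.1

**(a)** Fix a vertex $o$ and a fundamental domain $F$ for $K$. Define $f_0(kx)=ko$ for $x\in F$ and $k\in K$.

For $\varepsilon>0$, the kernel $e^{-\varepsilon d(v,w)}$ on the tree is positive definite [15]. So there is a Hilbert space $\mathcal H_\varepsilon$, densely spanned by unit vectors $e_v$, with $\langle e_v,e_w\rangle=e^{-\varepsilon d(v,w)}$. The group $K$ acts unitarily by $ke_v=e_{kv}$.

The group $Q$ acts unitarily on the $K$-equivariant maps $S\to\mathcal H_\varepsilon$ that are square-integrable on $F$. For $\xi(x)=e_{f_0(x)}$ and each $q\in Q$,

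$$\langle q\xi,\xi\rangle=\int_F e^{-\varepsilon d(f_0(q^{-1}x),f_0(x))}\,d\mu\longrightarrow\mu(F)\qquad(\varepsilon\to0).$$

By property (T), for small $\varepsilon$ there is a nonzero $Q$-invariant vector $\eta$.

Where $\eta(x)\ne0$, the function $v\mapsto|\langle\eta(x),e_v\rangle|$ is bounded and not identically zero. It tends to zero as $d(o,v)\to\infty$, as one sees by approximating $\eta(x)$ by finite combinations of the $e_w$. Hence the vertices at which it exceeds half its supremum form a nonempty bounded set. The center of this set is a vertex or the midpoint of an edge. In the latter case, select an endpoint using a $K$-invariant orientation.

This defines the required map on a non-null $Q\times K$-invariant set. The same argument applies to every non-null invariant subset of $S$, so exhaustion gives a map on all of $S$.

**(b)** We use induction on the height of $K/N$. If $K/N$ is finite, then $S$ has finite $N$-covolume. Otherwise, apply (a) to a tree on which $K/N$ acts with stabilizers of smaller height. By (2), the fiber over a vertex $v$ is $Q\times K_v$-invariant and has finite $K_v$-covolume. The induction hypothesis applies to each fiber. ∎

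## S2. Proof of Theorem II.2

For $v\in V$, Lemma II.1(a) gives a $Q_v$-invariant, $\Gamma'$-equivariant map $f_v$ from $\Sigma$ to the vertices of the Bass–Serre tree.

**Values and uniqueness.** No such map, even one defined only on a non-null invariant subset, can take values in $\Gamma/B$. Otherwise some non-null fiber would have finite covolume for a conjugate of $B'$. Lemma II.1(b), with $N=1$, would then give a $Q_v$-invariant set of finite positive measure. This is impossible, because $Q_v$ is infinite and has a fundamental domain.

Thus $f_v$ takes values in $V$. Suppose that a second such map $\tilde f_v$ differs from it on a non-null set. On that set, the neighbor of $f_v(x)$ in the direction of $\tilde f_v(x)$ defines a forbidden map into $\Gamma/B$. Hence $f_v$ is unique. Uniqueness gives

$$f_{gv}((g,h)x)=hf_v(x),$$

so $f_v$ is $\Gamma_v$-invariant. Interchanging the two actions gives maps $f_w^*:\Sigma\to V$ that are $\Gamma_w'$-invariant and $\Gamma$-equivariant.

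**Bijectivity.** Suppose that $E=\{f_v=w,\ f_w^*=u\}$ is non-null for some $u\ne v$. The sets

$$qE=\{f_v=w,\ f_w^*=qu\},\qquad q\in Q_v,$$

are disjoint and $\Gamma_w'$-invariant, and they have the same positive $\Gamma_w'$-covolume. They all lie in $\{f_v=w\}$, whose $\Gamma_w'$-covolume is finite by (2). This is a contradiction.

Together with the symmetric argument, this shows that $\{f_v=w\}=\{f_w^*=v\}$. So $\varphi_x(v)=f_v(x)$ is a bijection, with inverse $w\mapsto f_w^*(x)$.

**Properties.** Apply (2) to the maps $f_v$, $f_w^*$, $(f_v,f_u)$ and $(f_w^*,f_y^*)$, and use (4). This gives (c) and the assertions about pieces in (a). A non-null $(H,K)$-piece has finite measure exactly when $H$ is finite, and also exactly when $K$ is finite. This completes (a).

The quotient $\Gamma_w/Q_w\cong B_w$ has finite height. By Lemma II.1(b), $\Sigma_{v,w}$ is covered by countably many $Q_v\times Q_w'$-invariant sets of finite $Q_w'$-covolume. Symmetrically, it is covered by countably many such sets of finite $Q_v$-covolume. The pairwise intersections are $(Q_v,Q_w)$-pieces covering $\Sigma_{v,w}$. If $\Sigma_{v,w}$ is non-null, then $Q_v$ and $Q_w$ are measure equivalent, so their labels agree. ∎

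## S3. Proof of Lemma III.1

**(a)** Every $(H,K)$-piece is an $(H_0,K_0)$-piece. Conversely, the $H\times K'$-saturation of an $(H_0,K_0)$-piece is a finite union of such pieces, and so is an $(H,K)$-piece. By (5), $\iota(H_0,K_0)$ is $H\times K'$-invariant. For every invariant $S\subset\Omega(H,K)$, we therefore have

$$[H:H_0]\,\mu(S/H)=\mu(S/H_0)=[K:K_0]\int_{S/K'}\iota(H_0,K_0)\,d\mu.$$

**(b)** Choose an $(H,K)$-piece $S$ containing a non-null $(H,K_0)$-piece $E$. Let $N(x)$ be the number of cosets $kK_0'\subset K'$ with $x\in kE$. This function is $H\times K'$-invariant, and

$$\int_{S/K'}N\,d\mu=\mu(E/K_0')<\infty.$$

After intersecting $S$ and $E$ with $\{N\le R\}$ for large $R$, we may assume that $N$ is bounded and $E$ is still non-null. Then

$$[K:K_0]\,\mu(E/H)=\int_{S/H}N\,d\mu<\infty.$$

**(c)** Let $F$ be a fundamental domain for $L\times H$. For $l\in L$, let $p_l$ be the $H\times K'$-invariant function such that

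$$\mu\big((E\cap lHF)/H\big)=\int_{E/H}p_l\,d\mu$$

for all $H\times K'$-invariant $E\subset S$. It exists by the Radon–Nikodym theorem, since $S\subset\Omega(H,K)$. We have $\sum_l p_l=1$ and $p_{l_1l}(l_1x)=p_l(x)$.

The set $M(x)$ of maximizers of $l\mapsto p_l(x)$ is thus finite and nonempty, and $M(lx)=lM(x)$. Since $L$ is torsion-free, it acts freely on its finite nonempty subsets. Choose one subset from each orbit, and let $S_0$ consist of the points $x$ for which $M(x)$ is a chosen subset.

Then $S_0$ is an $H\times K'$-invariant fundamental domain for $L$. So $S_0/H$ and $S_0/K'$ are fundamental domains for $L\times H$ and $L\times K'$. The formula is now the definition of $\iota(H,K)$ on $S_0$. The reverse statement follows by symmetry.

**(d)** Write $\iota_0=\iota(H_0,K_0)$ and $\iota_i=\iota(H_0H_i,K_0K_i)$ for $i=1,2$. These functions and their domains are $H\times K'$-invariant. Let $S$ be an invariant set on which all four local indices are defined. Applying (c) successively with $L=H_2$, $L=H_2\times K_1'$ and $L=K_1'$ gives

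$$\mu(S/H)=\int_{S/(H_2\times K_0'K_1')}\iota_1\,d\mu=\int_{S/(H_0H_2\times K_1')}\frac{\iota_1}{\iota_0}\,d\mu=\int_{S/K'}\frac{\iota_1\iota_2}{\iota_0}\,d\mu.$$

The claim follows from the uniqueness of $\iota(H,K)$. ∎

## S4. Proof of Lemma III.2

Each $B_j$ lies in $D$, and $D$ is marked twice. So for every $v\in V$ there is a vertex $u\ne v$ with $B_v\subset B_u$.

The sets $E=\Sigma_{v,w}\cap\Sigma_{u,y}$, for $y\ne w$, cover $\Sigma_{v,w}$ and are $(B_v,B_w\cap B_y)$-pieces. Their saturations $B_w'E$ are $B_v\times B_w'$-invariant and have finite $B_w'$-covolume. Symmetrically, $\Sigma_{v,w}$ is covered by countably many invariant sets of finite $B_v$-covolume. Taking intersections gives

$$\Sigma_{v,w}\subset\Omega(B_v,B_w).$$

Thus $\tau_v$ is defined, and its equivariance follows from (5).

Let $S=\Sigma_{v,v}$. By Theorem II.2(b) and (1), we have $\iota(Q_v,Q_v)=1$ on $S$. Apply Lemma III.1(c) to the pair $(B_v,B_v)$ with $L=Q_v$, and then to $(Q_v,Q_v)$ with $L=B_v'$. We obtain

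$$\mu(S/\Gamma_v)=\int_{S/(Q_v\times B_v')}\tau_v\,d\mu=\int_{S/\Gamma_v'}\tau_v\,d\mu.$$

By Theorem II.2(c), this is (6).

For the last assertion, we may assume $u\ne v$. Put $H_0=B_u\cap B_v$. The set $\Sigma_{u,y}\cap\Sigma_{v,w}$ lies in $\Omega(H_0,B_y\cap B_w)$ by Theorem II.2(a). It also lies in $\Omega(B_u,B_y)=\Omega(H_0,B_y)$. If it is non-null, Lemma III.1(b) gives $[B_y:B_y\cap B_w]<\infty$. ∎

## S5. Proof of Lemma III.3

All the $\tau_v$ are $\Gamma'$-invariant, so it suffices to prove (7) on $\Sigma_{v_D,v_D}$. On this set, Lemma III.2 says that

$$[B_u:B_u\cap D]<\infty\quad\Longrightarrow\quad[B_{\varphi_x(u)}:B_{\varphi_x(u)}\cap D]<\infty.\tag{S.1}$$

We will use the exponent sums of $b$ and $z$, which are homomorphisms $\Gamma\to\mathbb Z$.

### 1. The planes in $D$

Let $j\in\{Z,0,1\}$ and $y=\varphi_x(v_j)$. We first check that $r(B_y)=B_j$.

For $j=Z$, this holds because $z$ is central in $B$. For $j=0,1$, write $r(B_y)=gB_jg^{-1}$ with $g\in G$. By (S.1), a nontrivial power of $ga^jbg^{-1}$ lies in $\langle a,b\rangle$. In the Bass–Serre tree of $G$, this power fixes both the base vertex and its translate by $g$. Its $b$-exponent is nonzero, so it fixes no edge. Hence $g\in\langle a,b\rangle$, as required.

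The map $r$ is injective on $B_y$ and is the identity on $D$. So $B_y\cap D$ is a subgroup of the same finite index in $B_y$ and in $B_j$. Lemma III.1(a) gives

$$\tau_j=\iota(B_j,B_j)\qquad(j=Z,0,1).$$

Also, $\tau_D=\iota(D,D)$.

For $y=\varphi_x(v_P)$, the group $B_y\cap D$ has rank two and $b$-exponent zero. It therefore has finite index in $P$. Hence $\kappa=\iota(P,P)$ is defined throughout $\Sigma_{v_D,v_D}$.

Any two of $a,b,ab$ form a basis of $\langle a,b\rangle$. Lemma III.1(d), with $H_0=K_0=\langle z\rangle$, yields

$$\kappa\tau_0=\kappa\tau_1=\tau_0\tau_1=\tau_D\tau_Z.$$

Thus $\kappa=\tau_0=\tau_1$ and $\tau_0^2=\tau_D\tau_Z$.

### 2. A determinant identity

Define $\pi:\Gamma\to\mathrm{Aff}(\mathbb Q)\times\mathbb Z$ by killing $b$ and the $Q_j$, and by sending $a$ to translation by $1$, $t_i$ to multiplication by $p_i/q_i$, and $z$ to the generator of $\mathbb Z$. It identifies $P$ with $\mathbb Z^2\subset\mathbb Q\times\mathbb Z$.

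For a vertex $u$ of type $Z$, $+$ or $-$, the map $\pi$ takes $B_u$ isomorphically onto $\mathbb Z(s(u),1)$. Here the *slope* $s(u)$ lies in $\{0\}$, $A$ or $-A$, respectively.

Put $u_0=v_Z$ and $u_{\pm1}=v_\pm$. For every other $\alpha\in A\cup(-A)$, choose a vertex $u_\alpha\in Gv_+\cup Gv_-$ of slope $\alpha$. Since $G$ commensurates $\langle a\rangle$, the group $B_{u_\alpha}\cap P$ has finite index in $B_{u_\alpha}$. By (S.1) and the vanishing of the $b$-exponent, the same holds for $y_\alpha=\varphi_x(u_\alpha)$.

Write $\sigma_\alpha=s(y_\alpha)$. Since types are preserved, $\sigma_0=0$ and $\sigma_\alpha$ has the sign of $\alpha$. There are positive integers $M_\alpha,N_\alpha$ such that

$$B_{u_\alpha}\cap P=\mathbb ZM_\alpha(\alpha,1),\qquad B_{y_\alpha}\cap P=\mathbb ZN_\alpha(\sigma_\alpha,1).$$

By Lemma III.1(a), the local index of this pair is $\tau_{u_\alpha}M_\alpha/N_\alpha$.

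If $\alpha\ne\beta$, then $B_{u_\alpha}\cap B_{u_\beta}$ is trivial. Theorem II.2(a) gives $\sigma_\alpha\ne\sigma_\beta$. The two pairs of cyclic groups therefore generate subgroups of $P$ of indices

$$M_\alpha M_\beta|\alpha-\beta|\qquad\text{and}\qquad N_\alpha N_\beta|\sigma_\alpha-\sigma_\beta|.$$

Compute the local index of these subgroups once by Lemma III.1(a) and once by Lemma III.1(d). The factors $M$ and $N$ cancel, leaving

$$\tau_{u_\alpha}\tau_{u_\beta}\,|\sigma_\alpha-\sigma_\beta|=\kappa\,|\alpha-\beta|.\tag{S.2}$$

### 3. The slopes

Taking $\beta=0$ in (S.2) gives

$$\tau_{u_\alpha}=\frac{\kappa\alpha}{\tau_Z\sigma_\alpha}.\tag{S.3}$$

Substituting this into (S.2), we find that for nonzero $\alpha,\beta$,

$$\left|\frac1{\sigma_\alpha}-\frac1{\sigma_\beta}\right|=\frac{\tau_Z^2}{\kappa}\left|\frac1\alpha-\frac1\beta\right|.$$

Take $\beta=-\alpha$ and let $\alpha\to+\infty$ in $A$. Since $\sigma_\alpha$ and $\sigma_{-\alpha}$ have opposite signs, $1/\sigma_\alpha\to0$. Taking $\beta=\pm1$ and passing to the same limit now gives

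$$\tau_Z^2/\kappa=1/|\sigma_{\pm1}|\in A.$$

By (S.3), $\tau_+=\tau_-=\tau_Z$. As $\kappa=\tau_0$, this proves (7).

### 4. Invariance of $\tau_Z$

We now work on all of $\Sigma$. If $g$ commutes with $z$, then $B_{gv_Z}=B_{v_Z}=\langle z\rangle$. By Lemma III.2, the groups $B_{\varphi_x(gv_Z)}$ and $B_{\varphi_x(v_Z)}$ are commensurable. The $z$-exponent maps each isomorphically onto $\mathbb Z$, so their intersection has the same index in both. Lemma III.1(a) gives $\tau_{gv_Z}=\tau_{v_Z}$, which says that $\tau_Z$ is $g$-invariant. ∎

## S6. Proof of Theorem III.4

**Upper bound.** Let $\Sigma$ be ergodic of index $c$. The element $z$ commutes with $B$ and with every $Q_j$ other than $Q_+$ and $Q_-$. So $\tau_Z$ is invariant under these groups. Since $\tau_Z=\tau_\pm$, it is also invariant under $Q_\pm$. It is therefore $\Gamma\times\Gamma'$-invariant, and hence constant. By (6), $\tau_Z=c$.

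On the probability space $\Sigma/\Gamma'$, equations (6) and (7) give

$$\int\tau_0\,d\mu=c,\qquad\int\tau_0^2\,d\mu=c\int\tau_D\,d\mu=c^2.$$

Thus $\tau_0=c$ almost everywhere, and $c=\tau_Z^2/\tau_0\in A$.

**Lower bound.** Let $\Gamma(n)$ consist of the elements whose $z$-exponent is divisible by $n$. This subgroup has index $n$. Every $B_j$ contains an element of $z$-exponent $1$, so $\Gamma(n)$ acts on the Bass–Serre tree with the same quotient star as $\Gamma$. It is therefore the marked group built from $G\times\langle z^n\rangle$ and the subgroups $B_j\cap\Gamma(n)$.

Identify $G\times\langle z^n\rangle$ with $B$ by sending $z^n$ to $z$. The marked subgroups become those in the table, except that $B_\pm$ is replaced by $\langle a^{\pm n}z\rangle$.

For $\alpha\in A$, there are $g\in G$ and positive integers $p,q$ with $p/q=\alpha$ and $ga^qg^{-1}=a^p$. Then $g$ conjugates $\langle a^{\pm q}z\rangle$ to $\langle a^{\pm p}z\rangle$. Replacing a marked subgroup by a conjugate does not change the isomorphism type of (3), since one may conjugate its $Q_j$ by the same element. Hence there is an isomorphism $\theta:\Gamma(p)\to\Gamma(q)$.

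The quotient of $\Gamma\times\Gamma$ by the graph of $\theta$, with counting measure, is a transitive self-coupling of index $q/p=\alpha^{-1}$. As $\alpha\in A$ was arbitrary, $A\subset I_{\rm ME}(\Gamma)$. ∎

## S7. Proof of Lemma IV.1

Since $\varphi_x$ preserves labels, the type of $\varphi_x(v_j)$ is $\gamma_j(x)j$ for a unique $\gamma_j(x)\in\mathbb F$. The function $\gamma_j$ is invariant under $\Gamma_{v_j}\times\Gamma'$.

Suppose that a vertex $i$ of $\mathcal C$ is not an endpoint of an edge $e$. The retraction $\Gamma\to B\to G_i$ kills every conjugate of $B_e$ and is injective on every conjugate of $B_i$. So such conjugates intersect trivially.

Now let $i$ be an endpoint of $e$. Then $B_i\cap B_e$ is infinite. By Theorem II.2(a) and the previous paragraph, $\gamma_i(x)i$ is an endpoint of $\gamma_e(x)e$. The endpoints of $e$ lie in different orbits and the action is free, so $\gamma_i(x)=\gamma_e(x)$.

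Since $\mathcal C$ is connected, all the functions $\gamma_j$ coincide. The groups $\Gamma_{v_j}$ generate $\Gamma$, so the common function is $\Gamma\times\Gamma'$-invariant. By ergodicity it is a constant $\gamma$. Consequently, $\varphi_x$ maps the vertices of type $j$ bijectively onto those of type $\gamma j$.

Fix a vertex $i$ of $\mathcal C$, with label $n$. By Theorem II.2(c), $\Sigma$ has the same index as $\Sigma_{v_i,v_{\gamma i}}$. This is a coupling of $T_{\alpha_i}\times Q(n)$ with $T_{\alpha_{\gamma i}}\times Q(n)$. The Künneth formula [18] and (8) give

$$\beta_{2n+1}(T_\alpha\times Q(n))=C\alpha\,\beta_{2n}(Q(n))\in(0,\infty).$$

By (1), the index is $\alpha_i/\alpha_{\gamma i}=\lambda(\gamma)^{-1}$. ∎

## S8. Proof of Lemma IV.2

Put $c=\lambda(\gamma)>1$. Fix a standard nonatomic probability space $(X,\nu)$ and a subset $Y$ of measure $1/c$. We write $H\ltimes X$ for the groupoid of an action, and $\mathcal G|_Y$ for the arrows of a groupoid $\mathcal G$ with both ends in $Y$.

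We construct an ergodic action of $\Gamma$ on $X$ and an action on $Y$ such that

$$(\Gamma\ltimes X)|_Y\cong\Gamma\ltimes Y.\tag{S.4}$$

All groupoid isomorphisms below are measurable and are the identity on $Y$. The actions need not be free. The changes of free basis are of the kind used by Gaboriau [19] and Hjorth [20].

### 1. Actions of the free factors

Let $i$ be a vertex of $\mathcal C$. The groups $G_i$ and $G_{\gamma i}$ are measure equivalent. By [5], they have free ergodic probability-preserving actions whose orbit relations are isomorphic on subsets of positive measure.

Restricting an ergodic relation to a set of measure $s$ divides its $\ell^2$-Betti numbers by $s$ [3]. By (8), the two subsets therefore have measure ratio $1/c$. Ergodicity allows us to take the second subset to be the whole space. We thus obtain measure-preserving actions with

$$(G_i\ltimes X)|_Y\cong G_{\gamma i}\ltimes Y.\tag{S.5}$$

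For each edge $e$, let one free generator of $G_e$ act by an ergodic measure-preserving transformation $T$, and let the others act trivially. Finally, let every $Q_j$ act trivially. This defines an action of $\Gamma$ on $X$ in which every $G_j$ is ergodic.

### 2. Restricting the free product

For $j\in J$ and $x\in X\setminus Y$, choose measurably an arrow $p_j(x)$ of $G_j\ltimes X$ from $x$ into $Y$. When $j$ is an edge, use the first entrance into $Y$ under $T$. The groupoid $G_j\ltimes X$ is obtained from its restriction to $Y$ by freely adjoining these arrows.

The incidence graph on $J$ is a tree. For fixed $x$ and a fixed $j_0\in J$, we may therefore replace the free family $(p_j(x))_{j\in J}$ by $p_{j_0}(x)$ together with the arrows

$$d_{i,e}(x)=p_i(x)p_e(x)^{-1},\qquad i\text{ an endpoint of }e.$$

These last arrows have both ends in $Y$. Restricting to $Y$ removes only the generators $p_{j_0}(x)$. The same reasoning applies to the subtree $\{i,e,k\}$ for an edge $e=\{i,k\}$.

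Let $\mathcal K_e$ be obtained from $(G_e\ltimes X)|_Y$ by freely adjoining all the $d_{i,e}(x)$ and $d_{k,e}(x)$. We have shown that

$$(B\ltimes X)|_Y=\Big(\mathop{\ast}_i(G_i\ltimes X)|_Y\Big)*\Big(\mathop{\ast}_e\mathcal K_e\Big),\tag{S.6}$$

$$(B_e\ltimes X)|_Y=(G_i\ltimes X)|_Y*\mathcal K_e*(G_k\ltimes X)|_Y.\tag{S.7}$$

### 3. Absorbing the extra generators

We claim that $\mathcal K_e\cong F_\infty\ltimes Y$ for some action of $F_\infty$. The groupoid $\mathcal K_e$ has a free basis consisting of three families.

- The arrows of the first-return transformation $T_Y$, which is ergodic.
- Loops $\ell_1(y),\ell_2(y),\dots$ at each $y\in Y$, coming from the generators of $G_e$ that act trivially.
- The arrows $d_{i,e}(x)$ and $d_{k,e}(x)$. Partitioning according to the group elements in $p_i$, $p_e$ and $p_k$, we arrange these into families $\psi_n$, $n\ge1$, over measure-preserving bijections $U_n\to V_n$ between subsets of $Y$.

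Since $T_Y$ is ergodic, there is a bijection $\psi_n^*:Y\setminus U_n\to Y\setminus V_n$ that is piecewise a power of $T_Y$. For $y\notin U_n$, replace $\ell_{2n}(y)$ by its composite with the corresponding arrow of $\psi_n^*$. This is a change of free basis, because the generators belonging to $T_Y$ remain unchanged.

Together with $\psi_n$, the modified arrows form a family over a bijection of all of $Y$. Infinitely many loops remain at every point, and we enumerate them again. The resulting free basis consists of a countably infinite collection of families over bijections of $Y$. This proves the claim.

Identify $\mathcal K_e$ with $G_{\gamma e}\ltimes Y$. By (S.5)–(S.7), we obtain an isomorphism

$$(B\ltimes X)|_Y\cong B\ltimes Y$$

that takes $(B_j\ltimes X)|_Y$ onto $B_{\gamma j}\ltimes Y$ for every $j\in J$.

### 4. Adjoining the marks

The groupoid $\Gamma\ltimes X$ is obtained from $B\ltimes X$ by adjoining a copy of each $Q_j$ at every point. The relations say that each arrow of $B_j\ltimes X$ conjugates the copy at its source to the copy at its target by the identity of $Q_j$.

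Since $Y$ meets every $B_j$-orbit, these relations eliminate the copies over $X\setminus Y$. The remaining relations are exactly those for arrows of $(B_j\ltimes X)|_Y$. As $Q_j$ and $Q_{\gamma j}$ are copies of the same group, the isomorphism of Step 3 extends to (S.4).

Finally, let $\Sigma$ be the set of arrows of $\Gamma\ltimes X$ with target in $Y$. Equip it with counting measure integrated over the sources. One copy of $\Gamma$ acts by composition at the source, and the other acts by composition at the target through (S.4). These actions commute and preserve the measure.

The identity arrows over $Y$ form a fundamental domain of measure $1/c$ for the first action. A measurable choice of one arrow from each source is a fundamental domain of measure $1$ for the second. The quotient by the second action is $X$, on which $\Gamma$ is ergodic. Hence $\Sigma$ is an ergodic self-coupling of index $1/c=\lambda(\gamma)^{-1}$. ∎
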